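\documentclass[12pt,letterpaper]{article}
\usepackage{setspace,amsmath,amssymb,theorem,cite,appendix}
\usepackage[margin=1in]{geometry}

\title{A Class of Nonlocal Quantum Correlations\\ with Zero Secret-Key Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theorembodyfont{\normalfont}
\newtheorem{Remark}{Remark}
\newtheorem{Theo}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newenvironment{proof}{\medskip\par\noindent{\bf Proof:\,}}{\mbox{\,$\blacksquare$}\par\medskip}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\T}{\mathsf{T}}

\begin{document}
\maketitle
\setstretch{1.1}

\begin{abstract}
We study key distribution between two users whose devices may have been built
by an eavesdropper. Bell nonlocality is necessary for this task. It is known to
be insufficient when the users announce the inputs of their devices, but the
question has remained open for general protocols. We settle it: there are
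nonlocal quantum correlations from which no protocol extracts a single secret
bit, even with private and adaptive inputs and unlimited public discussion, and
with which no pre-shared key can be lengthened. First, we give a single-letter
condition for zero key. It asks that the eavesdropper be less noisy than a
virtual eavesdropper described by operators that need not commute. Secondly, we
verify this condition for the isotropic CHSH correlations with CHSH value
$2<S\le 2.0004$. As a by-product, we obtain a classical source on which the
Gohari--Anantharam upper bound on the secret-key capacity is not tight. Finally,
we show that the example is not isolated. In any finite Bell scenario, the
conclusion holds for all nonlocal correlations near any point in the relative
interior of a CHSH facet. This covers the standard device-independent setup
just above its locality threshold.
\end{abstract}

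\newpage
\section{Introduction}

The use of Bell inequalities to certify secrecy goes back to Ekert \cite{Ekert}.
It later grew into device-independent key distribution, where security rests only
on the observed input-output statistics of the devices \cite{BHK,Acin07,VV}; see
\cite{Review} for a survey. We call these statistics a {\it behavior}. A local
behavior gives no key, because the eavesdropper may hold the hidden variable.
The basic question is the converse: does every nonlocal quantum behavior give a
key? For some special behaviors, an arbitrarily small amount of nonlocality is
enough \cite{WBC,Farkas24}. A negative answer has to rule out every way of using
the devices, and the existing negative results do so only for restricted
protocols.

Reference \cite{Farkas21} considers {\it standard} protocols, in which the users
announce their inputs. The eavesdropper mixes local and nonlocal devices and
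processes her data according to the announced inputs. It is shown there that
some nonlocal Werner states give no key under such protocols, for any projective
measurements. Related bounds appear in \cite{Lukanowski,WDH}. Protocols that keep
inputs private are left open. Such protocols are of real interest. One party's
input is private in \cite{AGM}, where it is asked whether weakly nonlocal CHSH
correlations carry secrecy that cannot be extracted. A private input is also
used in the recent construction of a device-independent key from bound
entanglement \cite{DIbound}.

A second line of work compares receivers in the {\it less noisy} order
\cite{KM}. Ekrem and Ulukus \cite{EU} prove converses for parallel wiretap
channels by making this comparison in one sub-channel at a time. The comparison
then carries over to the whole channel, with no need for degradedness, and the
receiver used in it can be a virtual one. In key agreement, a virtual
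eavesdropper who makes the users conditionally independent, and who is more noisy
than the real one, certifies that there is no key \cite{GA,GGK}. Reference
\cite{PGR} uses this fact to prove that bound information exists. However, when
the inputs are private, such a virtual eavesdropper would be a local hidden
variable. The method therefore fails for every nonlocal behavior, see
Corollary~\ref{cor:GA}.

For trusted quantum devices, entangled states with no distillable key were found
recently \cite{OpenAI,Faisal}. These results prompted us to look for a converse
that does not rely on conditional independence. They cannot be applied to our
examples, since every state that violates the CHSH inequality is distillable
\cite{Masanes}.

In this paper, we keep the sub-channel comparison of \cite{EU} and enlarge the
class of virtual receivers to which it applies. Our contributions are as follows.

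\begin{enumerate}
\item We introduce virtual eavesdroppers described by positive semidefinite
operators, which can represent nonlocal behaviors. We show that if the real
eavesdropper is less noisy than such a virtual one in a single round, then no
protocol generates a key in any number of rounds.

\item We construct such a virtual eavesdropper for the isotropic CHSH behavior
with $2<S\le 2.0004$. Hence, nonlocality is not sufficient for device-independent
key distribution. To our knowledge, no nonlocal behavior was previously known to
be useless for unrestricted protocols. We deduce that the upper bound of
\cite{GA} is not tight, and that behaviors with no key can be almost perfectly
distinguishable from local ones.

\item We extend the construction to arbitrary finite alphabets and to every facet
of the local polytope that has a certain connectivity property and a quantum
violation. All CHSH facets qualify. This gives open sets of nonlocal quantum
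behaviors with no key, which include the setup of \cite{Acin07} at suitable
noise levels.
\end{enumerate}

\section{Parallel Devices with a Less Noisy Eavesdropper}
\label{sec:model}

A pair of devices takes an input $x$ from Alice and an input $y$ from Bob, and
returns outputs $a$ and $b$ with probability $P(a,b|x,y)$. All alphabets are
finite. All behaviors are no-signaling, i.e., $\sum_aP(a,b|x,y)$ does not depend
on $x$ and $\sum_bP(a,b|x,y)$ does not depend on $y$. We write $\xi=(x,a)$ and
$\zeta=(y,b)$, call $s=(\xi,\zeta)$ a {\it cell}, and abbreviate $P(a,b|x,y)$ as
$P(s)$. A behavior is {\it deterministic} if $a$ is a function of $x$ and $b$ is a
function of $y$. These two functions are the {\it strategies} of the users. A
behavior is {\it local} if it is a mixture of deterministic behaviors, and
{\it quantum} if it arises from local measurements on a finite-dimensional state.

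An {\it attack} on $P$ is a finite decomposition
\begin{align}
P=\sum_e q_eP_e,\qquad q_e>0 \label{attack}
\end{align}
into quantum behaviors. In round $i$, the eavesdropper draws $E_i$ from $q$,
independently of the other rounds, and supplies devices that implement $P_{E_i}$.
She keeps only the classical sequence $E^n$. The users then see exactly the
statistics of $n$ independent copies of $P$. This attack is allowed in all the
usual models of device-independent security, so a converse against it holds in
all of them.

A {\it protocol} uses $n$ pairs of devices, private randomness, a secret seed
$R\in\{0,1\}^{\ell_0}$ shared in advance and independent of the devices, and an
authenticated public channel. Each user queries each of his or her devices once,
in any order. An input may depend on everything that the user has seen so far,
and need never be disclosed. Queries and public messages may be interleaved. The
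transcript is denoted by $C$. At the end, the users either abort publicly, or
accept and output keys $K,K'\in\{0,1\}^{\ell}$. The protocol is
{\it $\epsilon$-secure} against the attack (\ref{attack}) if
\begin{align}
\Pr[\text{abort}]&\le\epsilon,\qquad\qquad \Pr[\text{accept},K\neq K']\le\epsilon
\label{sec1}\\
\Pr[\text{accept}]&\cdot
d_{\rm TV}\big(P_{KE^nC|\text{accept}},\,
\mathrm{Unif}\times P_{E^nC|\text{accept}}\big)\le\epsilon \label{sec2}
\end{align}
We say that $P$ is {\it keyless} if there is an attack against which every
$\epsilon$-secure protocol with $\epsilon<1/8$ has $\ell\le\ell_0$, whatever $n$
is. This is stronger than having zero secret-key capacity.

A {\it virtual eavesdropper} for $P$ consists of positive semidefinite operators
$A_\xi$ and $B_\zeta$ on finite-dimensional real inner product spaces
$\mathcal{H}_A$ and $\mathcal{H}_B$, and a vector
$\psi\in\mathcal{H}_A\otimes\mathcal{H}_B$, such that
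\begin{align}
P(s)=\ip{\psi}{Z_s\psi},\qquad Z_s=A_\xi\otimes B_\zeta \label{virtual}
\end{align}
for every cell. The eavesdropper of (\ref{attack}) is {\it less noisy} than this
virtual eavesdropper if there are vectors
$v_e\in\mathcal{H}_A\otimes\mathcal{H}_B$ with
\begin{align}
\ip{v_e}{\psi}=1\quad\text{for all }e,\qquad\qquad
\sum_e q_eP_e(s)\,v_ev_e^{\T}\preceq Z_s\quad\text{for all }s \label{ln}
\end{align}
Here $\preceq$ is the positive semidefinite order and $vv^{\T}$ is the operator
$\phi\mapsto\ip{v}{\phi}v$.

The following theorem, which is proved in Appendix~\ref{app:main}, turns this
single-letter condition into a converse for all protocols.

\begin{Theo}
\label{thm:main}
Suppose that the eavesdropper of an attack on $P$ is less noisy than some virtual
eavesdropper for $P$. Then, for every protocol without a seed and with outputs
$K,K'$ in any finite set, there is a function $\hat K$ of $(E^n,C)$ with
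\begin{align}
\Pr[\hat K\neq K]\le 2\Pr[K\neq K'] \label{guess}
\end{align}
Moreover, $P$ is keyless.
\end{Theo}

\begin{Remark}
If all $A_\xi$ and $B_\zeta$ are diagonal, then
$A_\xi(i,i)B_\zeta(j,j)\psi_{ij}^2/P(s)$ is a channel from the cell to a random
variable $J=(i,j)$. For independent inputs, the users are independent given $J$.
Condition (\ref{ln}) turns every estimator based on $J$ into an estimator based on
$E$ whose mean-square error is no larger, for every distribution of the cell. This
is the $\chi^2$ form of the less noisy order \cite{MP}. Thus, the diagonal case is
an instance of the criterion of \cite{GGK}.
\end{Remark}

\begin{Remark}
If the operators do not commute, the virtual eavesdropper is not a random
variable, and (\ref{virtual}) does not force $P$ to be local. The converse
survives because, for a fixed transcript and key value, Alice's data enter through
only two positive operators. Their parallel sum \cite{AD} takes the place of the
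conditional variance given $J$. The passage from one round to $n$ rounds, made in
\cite{EU} with the Csisz\'ar--K\"orner identity, is made here by taking tensor
products in (\ref{ln}).
\end{Remark}

It remains to show that a nonlocal behavior can meet the hypothesis of
Theorem~\ref{thm:main}. We do this first for one explicit family, and then for
whole neighborhoods.

\section{Isotropic CHSH Behaviors}
\label{sec:iso}

Let $x,y\in\{0,1\}$ and $a,b\in\{+1,-1\}$. The CHSH value \cite{CHSH} of a
behavior is $\sum_{x,y}(-1)^{xy}\,\mathbb{E}[ab|x,y]$, and it is at most $2$ for
local behaviors. The isotropic behavior with CHSH value $S$ is
\begin{align}
P_S(a,b|x,y)=\frac14\left(1+(-1)^{xy}ab\,\frac{S}{4}\right) \label{iso}
\end{align}
For $0\le S\le2\sqrt2$, it is produced by the usual CHSH measurements on a
two-qubit Werner state of visibility $S/(2\sqrt2)$. It is nonlocal for $S>2$.

Our main result is the next theorem, whose proof is in Appendix~\ref{app:iso}.

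\begin{Theo}
\label{thm:iso}
For $2<S\le2.0004$, the nonlocal quantum behavior $P_S$ is keyless.
\end{Theo}

\begin{Remark}
The attack is of the familiar convex-combination type \cite{AGM,Farkas21}. With
probability $(S-2)/0.8$, the eavesdropper supplies $P_{2.8}$. Otherwise, she
supplies one of the eight deterministic behaviors with CHSH value $2$, chosen
uniformly. The new ingredient is the virtual eavesdropper. It is a sum of
sub-channels with disjoint alphabets, like the sum channel of \cite{EU}. Eight
sub-channels are classical, and the real eavesdropper beats them with room to
spare. The ninth is a noisy two-qubit model that carries all the nonlocality. She
does not beat it, but her margin on the other eight covers the loss.
\end{Remark}

Next, we let the inputs $X$ and $Y$ be drawn independently and privately, with
outputs $A$ and $B$. An attack then defines a classical source $(U,V,E)$ with
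$U=(X,A)$ and $V=(Y,B)$. Gohari and Anantharam \cite{GA} bound the secret-key
capacity \cite{Maurer,AC} of such a source by
\begin{align}
B_{\rm GA}=\inf_J\Big\{I(U;V|J)+\max_{T,W}\big[I(W;J|T)-I(W;E|T)\big]\Big\}
\label{GA}
\end{align}
where $J$ is jointly distributed with $(U,V,E)$ and
$T\to W\to(U,V)\to(J,E)$. This bound is at most the intrinsic information. The
following corollary, proved in Appendix~\ref{app:cors}, shows that it cannot give
Theorem~\ref{thm:iso} and that it is not tight.

\begin{Cor}
\label{cor:GA}
For every attack on a nonlocal behavior, with independent uniform inputs, we have
$B_{\rm GA}>0$. In particular, the attack of Theorem~\ref{thm:iso} gives a source
with alphabet sizes $4$, $4$ and $9$ whose secret-key capacity is zero although
$B_{\rm GA}>0$.
\end{Cor}

The violation in Theorem~\ref{thm:iso} is small. In larger scenarios it can be
made as large as possible, as stated below and also proved in
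Appendix~\ref{app:cors}.

\begin{Cor}
\label{cor:far}
For every $\delta>0$, there are a two-player game and a keyless quantum behavior
that wins it with probability at least $1-\delta$, while no local behavior wins it
with probability more than $\delta$.
\end{Cor}

Up to this point, we have relied on the symmetry of $P_S$. Actual protocols often
have extra inputs for key generation, and their noise need not be symmetric. In
the next section, we give up the explicit constant and remove both restrictions.

\section{Behaviors Near a Facet of the Local Polytope}
\label{sec:facet}

We now allow arbitrary finite alphabets. Let $\mathcal{N}$ be the linear space of
arrays that satisfy the no-signaling equalities. It is spanned by the
deterministic behaviors. A Bell inequality can be written as
$\beta(P)=\sum_s\beta_sP(s)\le0$, after its constant is absorbed by normalization.
Let $\Lambda$ index the deterministic behaviors $P_\lambda$ with
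$\beta(P_\lambda)=0$. The inequality defines a {\it facet} if $\beta$ is not zero
on $\mathcal{N}$ and these behaviors span its kernel in $\mathcal{N}$. The
relative interior of the facet consists of the mixtures of the $P_\lambda$,
$\lambda\in\Lambda$, with all weights positive.

Two members of $\Lambda$ are {\it adjacent} if they have the same strategy for
Alice or the same strategy for Bob. For a cell $s$, let
\begin{align}
\Lambda_s=\{\lambda\in\Lambda:P_\lambda(s)=1\}
\end{align}
We call the facet {\it linked} if every $\Lambda_s$ is non-empty and connected
under adjacency.

The behaviors just outside a linked facet are described by the following theorem,
whose proof is in Appendix~\ref{app:facet}.

\begin{Theo}
\label{thm:facet}
Let $\beta\le0$ define a linked facet and be violated by some quantum behavior.
Let $P^*$ lie in the relative interior of the facet. Then $P^*$ has a neighborhood
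in which every behavior $P$ with $\beta(P)>0$ is quantum, nonlocal and keyless.
\end{Theo}

A {\it CHSH facet} of a general scenario is obtained by selecting two inputs for
each user, mapping the outputs of each selected input onto $\{+1,-1\}$, and
imposing the CHSH inequality. Such inequalities do define facets \cite{Pironio}.
The next corollary is proved in Appendix~\ref{app:chshfacet}.

\begin{Cor}
\label{cor:chsh}
Theorem~\ref{thm:facet} applies to every CHSH facet. In particular, consider the
setup of \cite{Acin07}, where a Werner state of visibility $v$ is measured with the
CHSH settings and Alice has a third setting aligned with one of Bob's. There is a
$v_1>1/\sqrt2$ such that this behavior is nonlocal and keyless for
$1/\sqrt2<v\le v_1$.
\end{Cor}

\begin{Remark}
The neighborhood in Theorem~\ref{thm:facet} depends on $P^*$, and may shrink as
$P^*$ approaches the boundary of the facet. There is thus no conflict with the
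special behaviors of \cite{WBC,Farkas24}, which give a key with arbitrarily little
nonlocality.
\end{Remark}

\begin{Remark}
Our results concern behaviors rather than states. The Werner states above are
distillable, so users with trusted devices can obtain a key from them. Also, for
standard protocols, \cite{Farkas21} covers a wider range of visibilities and all
projective measurements at once. What we remove is the restriction on the
protocol.
\end{Remark}

\section{Conclusions}

We asked whether Bell nonlocality suffices for device-independent key distribution
when the users may operate their devices in any way. It does not. We extended the
less noisy comparison to virtual eavesdroppers described by operators, and
constructed such eavesdroppers for weakly nonlocal isotropic CHSH behaviors and
for the behaviors near the relative interior of any linked facet with a quantum
violation. We have not optimized the constant $2.0004$. The exact CHSH threshold
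for unrestricted protocols remains open, as does the case of facets that are not
linked.

\begin{appendices}

\section{Proof of Theorem~\ref{thm:main}}
\label{app:main}

We begin with two standard lemmas.

\begin{Lem}
\label{lem:factor}
For a protocol without a seed, there are functions $f_{c,k}\ge0$ and
$g_{c,k'}\ge0$ such that
\begin{align}
\Pr[c,k,k',e^n]=\sum_{\xi^n,\zeta^n}f_{c,k}(\xi^n)\,g_{c,k'}(\zeta^n)
\prod_{i=1}^nq_{e_i}P_{e_i}(\xi_i,\zeta_i) \label{factor}
\end{align}
\end{Lem}
\begin{proof}
Fix $e^n$ and the private randomness of both users. Call $(\xi^n,c,k)$ consistent
for Alice if, on receiving Bob's messages in $c$ and the outputs in $\xi^n$, she
chooses the inputs in $\xi^n$, sends her messages in $c$ and outputs $k$. Define
consistency for Bob in the same way. A run $(\xi^n,\zeta^n,c,k,k')$ can occur only
if it is consistent for both. Suppose that it is. The user who queries pair $i$
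first draws an output from the marginal of $P_{e_i}$, which is well defined by
no-signaling. The other user draws from the conditional distribution. The run thus
has probability $\prod_iP_{e_i}(\xi_i,\zeta_i)$. Let $f$ and $g$ be the two
consistency indicators, each averaged over the private randomness of its user.
These two sources of randomness are independent, which gives (\ref{factor}).
\end{proof}

\begin{Lem}
\label{lem:parallel}
Let $F_0,F_1\succeq0$ and $L=(F_0+F_1)^{+}F_1$, where $+$ denotes the
pseudo-inverse. Then
\begin{align}
M=L^{\T}F_0L+(L-I)^{\T}F_1(L-I)
\end{align}
satisfies $M\preceq F_0$ and $M\preceq F_1$.
\end{Lem}
\begin{proof}
Fix a vector $u$. The function $w\mapsto\ip{w}{F_0w}+\ip{w-u}{F_1(w-u)}$ is
convex. Its gradient vanishes at $w=Lu$, because the range of $F_1$ lies in the
range of $F_0+F_1$. Its minimum is therefore $\ip{u}{Mu}$. Comparing with $w=u$ and
with $w=0$ gives the two claims.
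\end{proof}

The operator $M$ is the parallel sum of \cite{AD}.

\subsection{Extension to $n$ Rounds}

Let $A_{\xi^n}=\bigotimes_iA_{\xi_i}$, $B_{\zeta^n}=\bigotimes_iB_{\zeta_i}$,
$v_{e^n}=\bigotimes_iv_{e_i}$ and $\Psi=\psi^{\otimes n}$, with Alice's tensor
factors grouped before Bob's. If $0\preceq M_i\preceq N_i$ for all $i$, then
$\bigotimes_iM_i\preceq\bigotimes_iN_i$, as is seen by replacing one factor at a
time. Hence, (\ref{virtual}) and (\ref{ln}) give $\ip{v_{e^n}}{\Psi}=1$ and
\begin{align}
\prod_iP(\xi_i,\zeta_i)&=\ip{\Psi}{(A_{\xi^n}\otimes B_{\zeta^n})\Psi}
\label{nvirtual}\\
\sum_{e^n}\Big(\prod_iq_{e_i}P_{e_i}(\xi_i,\zeta_i)\Big)\ip{v_{e^n}}{\phi}^2
&\le\ip{\phi}{(A_{\xi^n}\otimes B_{\zeta^n})\phi}\quad\text{for all }\phi
\label{nln}
\end{align}

\subsection{The Eavesdropper's Estimate}

Fix a transcript $c$ and a key value $k$. Define
\begin{align}
F_1=\sum_{\xi^n}f_{c,k}(\xi^n)A_{\xi^n},\qquad
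F_0=\sum_{\tilde k\ne k}\sum_{\xi^n}f_{c,\tilde k}(\xi^n)A_{\xi^n}
\end{align}
Define $G_1$ and $G_0$ in the same way from $g$ and $B_{\zeta^n}$, and let
$G=G_0+G_1$. Take $L$ and $M$ from Lemma~\ref{lem:parallel}, and set
\begin{align}
\phi=(L\otimes I)\Psi,\qquad T_{c,k}(e^n)=\ip{v_{e^n}}{\phi}
\end{align}
For $j\in\{0,1\}$, we have $T_{c,k}(e^n)-j=\ip{v_{e^n}}{\phi-j\Psi}$. Therefore,
\begin{align}
\mathbb{E}\Big[\mathbf{1}\{C=c\}\big(T_{c,k}(E^n)-\mathbf{1}\{K=k\}\big)^2\Big]
&\le\sum_{j=0}^1\ip{\phi-j\Psi}{(F_j\otimes G)(\phi-j\Psi)}\label{e1}\\
&=\ip{\Psi}{(M\otimes G)\Psi}\label{e2}\\
&\le\ip{\Psi}{(F_1\otimes G_0+F_0\otimes G_1)\Psi}\label{e3}\\
&=\Pr\big[C=c,\ \mathbf{1}\{K=k\}\ne\mathbf{1}\{K'=k\}\big]\label{e4}
\end{align}
where (\ref{e1}) follows from (\ref{factor}) and (\ref{nln}), (\ref{e2}) from the
definitions of $\phi$ and $M$, (\ref{e3}) from Lemma~\ref{lem:parallel} and
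$G_0,G_1\succeq0$, and (\ref{e4}) from (\ref{factor}) and (\ref{nvirtual}).

Summing (\ref{e4}) over $c$ and $k$ gives $2\Pr[K\ne K']$. Let
$p_k=\Pr[K=k|E^n,C]$. Since the conditional mean minimizes the mean-square error,
\begin{align}
2\Pr[K\ne K']\ge\mathbb{E}\sum_kp_k(1-p_k)\ge\mathbb{E}\big[1-\max_kp_k\big]
\end{align}
The last expression is the error probability of the maximum a posteriori estimate
of $K$. This proves (\ref{guess}).

\subsection{Protocols with a Seed}

Consider an $\epsilon$-secure protocol. When it aborts, set $K=K'$ to a fixed
value, so that $\Pr[K\ne K']\le\epsilon$. Each seed value $r$ defines a protocol
without a seed, and hence an estimate $\hat K_r(E^n,C)$ that satisfies
(\ref{guess}) given $R=r$. Let $\mathcal{L}$ be the list of these estimates. It
depends only on $(E^n,C)$, it has at most $2^{\ell_0}$ entries, and
$\Pr[K\notin\mathcal{L}]\le2\epsilon$. Using (\ref{sec1}) on the left and
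(\ref{sec2}) on the right, we get
\begin{align}
1-3\epsilon\le\Pr[\text{accept},K\in\mathcal{L}]\le2^{\ell_0-\ell}+\epsilon
\end{align}
For $\epsilon<1/8$, this gives $2^{\ell_0-\ell}>1/2$, so $\ell\le\ell_0$. Thus,
$P$ is keyless.

\section{Proofs of Theorem~\ref{thm:iso} and Corollaries~\ref{cor:GA}
and~\ref{cor:far}}

\subsection{Sums of Virtual Sub-channels}
\label{app:sum}

We first put (\ref{ln}) in a form that is additive under direct sums. Fix a finite
family $\{P_e\}$ of quantum behaviors. A {\it sub-channel} consists of operators
$A_\xi,B_\zeta\succeq0$, a vector $\psi$ and vectors $u_e$ such that, with
$Z_s=A_\xi\otimes B_\zeta$,
\begin{align}
Z_s\psi=\sum_eP_e(s)u_e,\qquad\quad
u_e\in\mathrm{range}(Z_s)\ \text{ whenever }P_e(s)>0 \label{sub}
\end{align}
For each cell $s$, define
\begin{align}
c_{ee'}=P_e(s)P_{e'}(s)\ip{u_e}{Z_s^{+}u_{e'}},\qquad
D_s(t)=\sum_{\{e,e'\}}c_{ee'}(t_e-t_{e'})^2 \label{D}
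\end{align}
where $t$ is a real vector and the sum is over unordered pairs. The numbers
$c_{ee'}$ may be negative. From (\ref{sub}), we have
\begin{align}
\sum_{e'}c_{ee'}=P_e(s)\ip{u_e}{Z_s^{+}Z_s\psi}=P_e(s)\ip{u_e}{\psi}
\label{rowsum}
\end{align}

\begin{Lem}
\label{lem:sum}
Take finitely many sub-channels, indexed by $j$, with weights $w_j\ge0$. Let
\begin{align}
q_e=\sum_jw_j\ip{u_e^j}{\psi^j},\qquad P(s)=\sum_jw_j\ip{\psi^j}{Z_s^j\psi^j}
\end{align}
Suppose that $P$ is a behavior, that every $q_e$ is positive, and that
$\sum_jw_jD_s^j(t)\ge0$ for all $s$ and $t$. Then $P=\sum_eq_eP_e$ is an attack
that satisfies the hypothesis of Theorem~\ref{thm:main}.
\end{Lem}
\begin{proof}
Let $A_\xi=\bigoplus_jA_\xi^j$ and $B_\zeta=\bigoplus_jB_\zeta^j$. Let
$\psi=\bigoplus_j\sqrt{w_j}\,\psi^j$ and $u_e=\bigoplus_j\sqrt{w_j}\,u_e^j$, which
lie in the subspace $\bigoplus_j\mathcal{H}_A^j\otimes\mathcal{H}_B^j$. The
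operator $Z_s$ preserves every block $\mathcal{H}_A^j\otimes\mathcal{H}_B^{j'}$.
These data therefore form a sub-channel with $\ip{u_e}{\psi}=q_e$,
$\ip{\psi}{Z_s\psi}=P(s)$ and $D_s=\sum_jw_jD_s^j$. Taking the inner product of
(\ref{sub}) with $\psi$ gives $P=\sum_eq_eP_e$.

Set $v_e=u_e/q_e$, so that $\ip{v_e}{\psi}=1$. Fix $s$. For each $e$ with
$P_e(s)>0$, let
\begin{align}
m_e=\sqrt{P_e(s)/q_e}\,(Z_s^{+})^{1/2}u_e,\qquad y_e=t_e\sqrt{q_eP_e(s)}
\end{align}
By (\ref{rowsum}),
\begin{align}
D_s(t)=\sum_et_e^2q_eP_e(s)-\sum_{e,e'}c_{ee'}t_et_{e'}
=\sum_ey_e^2-\Big\|\sum_ey_em_e\Big\|^2
\end{align}
Since $D_s\ge0$, the matrix with columns $m_e$ has norm at most one. Equivalently,
$\sum_em_em_e^{\T}\preceq I$. We multiply by $Z_s^{1/2}$ on both sides and use the
range condition in (\ref{sub}) to get
$\sum_eq_eP_e(s)v_ev_e^{\T}\preceq Z_s$.
\end{proof}

We will use two kinds of classical sub-channels. In both,
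$\mathcal{H}_A=\mathcal{H}_B=\mathbb{R}$ and $\psi=1$.
\begin{itemize}
\item The {\it vertex sub-channel} of a deterministic behavior $P_\lambda$ has
$Z_s=P_\lambda(s)$, $u_\lambda=1$ and all other $u_e=0$. For it, $D_s=0$.
\item The {\it edge sub-channel} of an adjacent pair $\lambda,\lambda'$ has
$Z_s=(P_\lambda(s)+P_{\lambda'}(s))/2$, $u_\lambda=u_{\lambda'}=1/2$ and all other
$u_e=0$. Since one user has the same strategy in $\lambda$ and $\lambda'$, this
$Z_s$ is a product $A_\xi B_\zeta$. For it,
\begin{align}
D_s(t)=\tfrac14(t_\lambda-t_{\lambda'})^2\quad\text{if }
P_\lambda(s)=P_{\lambda'}(s)=1 \label{edge}
\end{align}
and $D_s=0$ otherwise.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:iso}}
\label{app:iso}

We write a deterministic behavior as its list of outputs
$\lambda=(a_0,a_1,b_0,b_1)$. The set $\Lambda$ of those with CHSH value $2$ forms
the following cycle under adjacency:
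\begin{align}
\begin{gathered}
({+}{-}{+}{+}),\ ({+}{+}{+}{+}),\ ({+}{+}{+}{-}),\ ({-}{+}{+}{-}),\\
({-}{+}{-}{-}),\ ({-}{-}{-}{-}),\ ({-}{-}{-}{+}),\ ({+}{-}{-}{+})
\end{gathered}
\label{cycle}
\end{align}
Under the uniform distribution on $\Lambda$, every product of an odd number of
coordinates has mean zero, and
\begin{align}
\mathbb{E}[a_0a_1]=\mathbb{E}[b_0b_1]=\mathbb{E}[a_0a_1b_0b_1]=0,\qquad
\mathbb{E}[a_xb_y]=\tfrac12(-1)^{xy} \label{moments}
\end{align}
The family $\{P_e\}$ consists of these eight behaviors and $P_\perp=P_{2.8}$, which
is quantum because $2.8<2\sqrt2$. All terminating decimals below are exact, except
in (\ref{table}).

\subsubsection{The Two-Qubit Sub-channel}

We identify $\mathbb{R}^2\otimes\mathbb{R}^2$ with the real $2\times2$ matrices,
with inner product $\ip{V}{W}=\frac12\mathrm{tr}(V^{\T}W)$. For symmetric $A$ and
$B$, the operator $A\otimes B$ acts as $V\mapsto AVB$. Let
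\begin{align}
\sigma_z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\sigma_x=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\tau=\sigma_z\sigma_x=\begin{pmatrix}0&1\\-1&0\end{pmatrix}
\end{align}
We take $\psi=I$, $A_{(x,a)}=(I+a\hat A_x)/2$ and $B_{(y,b)}=(I+b\hat B_y)/2$,
where
\begin{align}
\hat A_0=0.84\,\sigma_z,\qquad \hat A_1=0.84\,\sigma_x,\qquad
\hat B_y=0.6\,\big(\sigma_z+(-1)^y\sigma_x\big)
\end{align}
All $A_\xi$ and $B_\zeta$ are positive definite, so the range condition in
(\ref{sub}) holds. Direct multiplication gives
\begin{align}
\hat A_x\hat B_y=0.504\,\big[(-1)^{xy}I-(-1)^{(1-x)(1-y)}\tau\big] \label{AB}
\end{align}
In particular, $\ip{\psi}{Z_s\psi}=P_{2.016}(s)$. We set $u_\perp=0.02\,I$ and
$u_\lambda=U_\lambda/8$, with
\begin{align}
U_\lambda={}&0.98\,I+0.48\,(a_0\sigma_z+a_1\sigma_x)
+0.36\,\big[(b_0+b_1)\sigma_z+(b_0-b_1)\sigma_x\big]\nonumber\\
&-1.008\,a_0a_1b_0b_1\,\tau \label{U}
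\end{align}
From (\ref{moments}) and (\ref{AB}), we obtain
\begin{align}
\sum_\lambda u_\lambda+u_\perp&=I,&
\sum_\lambda a_xu_\lambda&=\hat A_x,\\
\sum_\lambda b_yu_\lambda&=\hat B_y,&
\sum_\lambda a_xb_yu_\lambda+0.7(-1)^{xy}u_\perp&=\hat A_x\hat B_y
\end{align}
We have $P_\lambda(s)=(1+aa_x)(1+bb_y)/4$ and
$Z_s\psi=(I+a\hat A_x)(I+b\hat B_y)/4$. These four identities therefore give the
equality in (\ref{sub}).

We next reduce the sixteen cells to two. Conjugating all matrices by $\sigma_z$
corresponds to the relabeling $(a_0,a_1,b_0,b_1)\to(a_0,-a_1,b_1,b_0)$.
Conjugating by $(\sigma_z+\sigma_x)/\sqrt2$ corresponds to
$(a_0,a_1,b_0,b_1)\to(a_1,a_0,b_0,-b_1)$. Both relabelings preserve $\Lambda$,
adjacency and $P_\perp$, and both carry (\ref{U}) along. They generate the
symmetry group of the square. This group acts transitively on the eight cells with
$ab=(-1)^{xy}$, and on the eight remaining cells. It suffices to treat one cell of
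each type.

\subsubsection{The Cell $x=y=0$, $a=b=+1$}

Here, $P_\perp(s)=0.425$, and $\Lambda_s$ consists of
$\lambda_0=({+}{+}{+}{+})$ and its two neighbors $\lambda_1=({+}{-}{+}{+})$ and
$\lambda_2=({+}{+}{+}{-})$. Using $0,1,2$ as indices, we have
\begin{align}
U_0=\begin{pmatrix}2.18&-0.528\\1.488&-0.22\end{pmatrix},\quad
U_1=\begin{pmatrix}2.18&0.528\\-1.488&-0.22\end{pmatrix},\quad
U_2=\begin{pmatrix}1.46&2.208\\0.192&0.5\end{pmatrix}
\end{align}
and
\begin{align}
A_\xi^{-1}=\begin{pmatrix}25/23&0\\0&25/2\end{pmatrix},\qquad
B_\zeta^{-1}=\frac{10}{7}\begin{pmatrix}2&-3\\-3&8\end{pmatrix}
\end{align}
Let $[V,W]=\ip{V}{Z_s^{-1}W}=\frac12\mathrm{tr}(V^{\T}A_\xi^{-1}WB_\zeta^{-1})$.
Rounded to three decimals,
\begin{align}
\begin{array}{lll}
{[U_0,U_1]}=-30.433,\quad&[U_0,U_2]=-33.267,\quad&[U_1,U_2]=7.278,\\[2pt]
{[U_0,I]}=-50.957,&[U_1,I]=26.298,&[U_2,I]=27.696
\end{array}
\label{table}
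\end{align}
By (\ref{D}), $c_{ij}=[U_i,U_j]/64$ and $c_{i\perp}=0.0085\,[U_i,I]/8$. Hence,
\begin{align}
c_{01},c_{02}>-0.52,\qquad c_{12}>0,\qquad 0<c_{1\perp},c_{2\perp}<0.03,\qquad
c_{0\perp}+c_{1\perp}+c_{2\perp}>0.003 \label{cbounds}
\end{align}
The form $D_s$ is unchanged when a constant is added to $t$, so we may assume
$t_0=0$. Denoting the form of this sub-channel by $D_s^{\rm q}$, we have
\begin{align}
D_s^{\rm q}(t)&\ge-0.52\,(t_1^2+t_2^2)+0.003\,t_\perp^2
-2t_\perp(c_{1\perp}t_1+c_{2\perp}t_2)\label{d1}\\
&\ge-0.52\,(t_1^2+t_2^2)-\frac{(c_{1\perp}t_1+c_{2\perp}t_2)^2}{0.003}\label{d2}\\
&\ge-1.12\,(t_1^2+t_2^2)\label{d3}
\end{align}
where (\ref{d1}) uses (\ref{cbounds}) and drops non-negative terms, (\ref{d2})
minimizes over $t_\perp$, and (\ref{d3}) uses the Cauchy--Schwarz inequality with
$c_{1\perp}^2+c_{2\perp}^2<0.0018$.

\subsubsection{The Cell $x=y=0$, $a=+1$, $b=-1$}

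Here, $P_\perp(s)=0.075$, and $\Lambda_s$ has the single element
$\lambda=({+}{-}{-}{+})$. The matrix $A_\xi^{-1}$ is as before, while
$B_\zeta^{-1}=\frac{10}{7}\left(\begin{smallmatrix}8&3\\3&2\end{smallmatrix}\right)$.
Thus, $\ip{I}{Z_s^{-1}I}=\frac{1000}{161}+\frac{125}{7}<25$. Applying
(\ref{rowsum}) with $e=\perp$ gives
\begin{align}
c_{\lambda\perp}=0.0015-(0.0015)^2\ip{I}{Z_s^{-1}I}>0
\end{align}
Therefore, $D_s^{\rm q}\ge0$ in this cell.

\subsubsection{Combining the Sub-channels}

Let $w=(S-2)/0.016$, so that $0<w\le1/40$. We give weight $w$ to the two-qubit
sub-channel, and weight $(1-w)/8$ to each of the eight edge sub-channels of the
cycle (\ref{cycle}). The resulting behavior is $(1-w)P_2+wP_{2.016}=P_S$. The
probabilities of the attack are $q_\perp=0.02\,w$ and
$q_\lambda=(1-0.02\,w)/8$, which are positive.

In a cell of the second type, every sub-channel has $D_s\ge0$. In a cell of the
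first type, with $t_0=0$, (\ref{edge}) and (\ref{d3}) give
\begin{align}
\sum_jw_jD_s^j(t)\ge\Big(\frac{1-w}{32}-1.12\,w\Big)(t_1^2+t_2^2)\ge0
\end{align}
because $(1-w)/32>0.03$ and $1.12\,w\le0.028$. Lemma~\ref{lem:sum} and
Theorem~\ref{thm:main} now show that $P_S$ is keyless.

\subsection{Proofs of Corollaries~\ref{cor:GA} and~\ref{cor:far}}
\label{app:cors}

For Corollary~\ref{cor:GA}, fix $J$ in (\ref{GA}), take $T$ constant and take
$W=(X,Y)$. The inputs are independent of $E$, so the expression in braces is at
least
\begin{align}
I(U;V|J)+I(X,Y;J)&\ge I(U;V|J)+I(X;J)+I(Y;J)\label{g1}\\
&=D\big(P_{XYABJ}\,\big\|\,P_XP_YP_JP_{A|XJ}P_{B|YJ}\big)\label{g2}\\
&\ge\min_{P'\text{ local}}D\big(P_XP_YP\,\big\|\,P_XP_YP'\big)\label{g3}
\end{align}
where (\ref{g1}) uses the independence of $X$ and $Y$, (\ref{g2}) follows by
expanding the logarithm, and (\ref{g3}) follows by marginalizing over $J$. The last
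quantity does not depend on $J$. It is positive because the local polytope is
closed and does not contain $P$.

A protocol for the source $(U,V,E)$ is a protocol in the sense of
Section~\ref{sec:model} in which the inputs are drawn privately. For the attack of
Theorem~\ref{thm:iso}, (\ref{guess}) and Fano's inequality give
$H(K|E^n,C)\le1+2\ell\Pr[K\ne K']$. This is $o(n)$ when $\ell=O(n)$ and
$\Pr[K\ne K']\to0$. Hence, the secret-key capacity is zero.

For Corollary~\ref{cor:far}, let $S=2.0004$ and regard $P_S^{\otimes m}$ as a
single behavior. It is quantum. It is also keyless, since a protocol for it is a
protocol for $P_S$. In the CHSH game, the inputs are uniform and the players win if
$ab=(-1)^{xy}$. The local value of this game is $3/4$, and $P_S$ wins it with
probability $1/2+S/8>3/4$. Fix $\omega$ strictly between these two numbers. Consider
the game of winning at least $\omega m$ out of $m$ parallel instances. The behavior
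$P_S^{\otimes m}$ wins it with probability tending to one, by the law of large
numbers. Rao's concentration bound \cite{Rao} states that, for any two-player game
and any $\omega$ above its local value, local players win at least $\omega m$ of $m$
parallel instances with probability exponentially small in $m$. Taking $m$ large
proves the corollary.

\section{Proofs of Theorem~\ref{thm:facet} and Corollary~\ref{cor:chsh}}

\subsection{Proof of Theorem~\ref{thm:facet}}
\label{app:facet}

Let $P_\perp$ be a quantum behavior with $\beta(P_\perp)>0$. After mixing it with a
little of the uniform behavior, we may assume that $P_\perp(s)>0$ for all $s$. The
family $\{P_e\}$ consists of $P_\perp$ and the $P_\lambda$, $\lambda\in\Lambda$.

\subsubsection{The Nonlocal Sub-channel}

Every quantum behavior has a realization over the real numbers \cite{MMG}. Let
$\bar A_\xi$ and $\bar B_\zeta$ be the measurement operators of such a realization
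of $P_\perp$. For $\eta\in[0,1]$, define
\begin{align}
A_\xi=\eta\bar A_\xi+(1-\eta)\frac{I}{n_A},\qquad
B_\zeta=\eta\bar B_\zeta+(1-\eta)\frac{I}{n_B}
\end{align}
where $n_A$ and $n_B$ are the numbers of outputs. Let $\delta(\eta)$ be the largest
eigenvalue of $\sum_s\beta_sZ_s$. It is continuous in $\eta$, and $\delta(1)>0$.
Also, $\delta(0)$ is the value of $\beta$ on the uniform behavior. This is negative,
because the uniform behavior is a mixture of all deterministic behaviors with
positive weights, and $\beta$ does not vanish on all of them.

Let $\eta_0=\inf\{\eta:\delta(\eta)>0\}$. Then $\eta_0<1$ and $\delta(\eta_0)=0$.
There are values of $\eta$ arbitrarily close to $\eta_0$ with $\delta(\eta)>0$.
Along them, $\delta(\eta)\to0$ while $\|Z_s^{-1}\|$ stays bounded. We may therefore
fix $\eta<1$ such that $\delta=\delta(\eta)>0$ and
\begin{align}
\theta\,\|Z_s^{-1}\|<1\quad\text{for all }s,\qquad\text{where }
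\theta=\delta/\beta(P_\perp)\label{small}
\end{align}
Let $\psi$ be a unit eigenvector for $\delta$. The behavior
$Q(s)=\ip{\psi}{Z_s\psi}$ has $\beta(Q)=\delta$.

Set $u_\perp=\theta\psi$. Each coordinate of the vector-valued array
$s\mapsto Z_s\psi-P_\perp(s)u_\perp$ lies in $\mathcal{N}$. Each is annihilated by
$\beta$, since
\begin{align}
\sum_s\beta_sZ_s\psi-\beta(P_\perp)u_\perp=\delta\psi-\delta\psi=0
\end{align}
The $P_\lambda$ span the kernel of $\beta$. Hence, the array equals
$\sum_\lambda P_\lambda(s)u_\lambda$ for some vectors $u_\lambda$. As every $Z_s$ is
invertible, we have constructed a sub-channel. We denote its form by
$D_s^{\rm q}$.

By (\ref{rowsum}) and (\ref{small}), the coefficient of $t_\perp^2$ in
$D_s^{\rm q}$ is
\begin{align}
\sum_{\lambda\in\Lambda_s}c_{\lambda\perp}
=\theta P_\perp(s)\Big(1-\theta P_\perp(s)\ip{\psi}{Z_s^{-1}\psi}\Big)>0
\end{align}
The minimum of $D_s^{\rm q}$ over $t_\perp$ is therefore a quadratic form in
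$(t_\lambda)_{\lambda\in\Lambda_s}$. It is unchanged when a constant is added to all
of these variables. Define
\begin{align}
\Delta_s(t)=\sum_{\substack{\{\lambda,\lambda'\}\subseteq\Lambda_s\\
\text{adjacent}}}(t_\lambda-t_{\lambda'})^2
\end{align}
Since $\Lambda_s$ is connected, $\Delta_s$ is positive definite modulo constants.
Thus, there is a finite $\kappa>0$ such that
\begin{align}
D_s^{\rm q}(t)\ge-\kappa\,\Delta_s(t)\quad\text{for all }s\text{ and }t
\label{kappa}
\end{align}
None of these choices depends on $P$.

\subsubsection{Combining the Sub-channels}

Write $P^*=\sum_\lambda p_\lambda P_\lambda$ with $p=\min_\lambda p_\lambda>0$. Let
$P$ be a behavior with $\beta(P)>0$, and let $w=\beta(P)/\delta$. The array $P-wQ$
lies in the kernel of $\beta$. As $P\to P^*$, we have $w\to0$ and $P-wQ\to P^*$. We
apply a fixed linear right inverse of the map
$(r_\lambda)\mapsto\sum_\lambda r_\lambda P_\lambda$ to $P-wQ-P^*$. This shows that,
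for $P$ close enough to $P^*$,
\begin{align}
P=wQ+\sum_\lambda r_\lambda P_\lambda\qquad\text{with all }r_\lambda\ge p/2
\end{align}
We give weight $w$ to the nonlocal sub-channel, and weight $\gamma=p/|\Lambda|$ to
the edge sub-channel of every adjacent pair in $\Lambda$. The edges at $\lambda$ use
up at most $|\Lambda|\gamma/2=p/2$ of the coefficient $r_\lambda$. The rest of
$r_\lambda$ goes to the vertex sub-channel of $\lambda$. The resulting behavior is
$P$.

We have $q_\perp=w\theta>0$. For small $w$, we also have
$q_\lambda=r_\lambda+w\ip{u_\lambda}{\psi}>0$. Finally, (\ref{edge}) and
(\ref{kappa}) give
\begin{align}
\sum_jw_jD_s^j(t)\ge\Big(\frac{\gamma}{4}-w\kappa\Big)\Delta_s(t)\ge0
\end{align}
for small $w$. By Lemma~\ref{lem:sum} and Theorem~\ref{thm:main}, $P$ is keyless. It
is quantum because it is a finite mixture of quantum behaviors, and it is nonlocal
because $\beta(P)>0$.

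\subsection{Proof of Corollary~\ref{cor:chsh}}
\label{app:chshfacet}

A CHSH facet has a quantum violation, so we only need to show that it is linked.
Project each strategy onto the two signs that enter the inequality. A deterministic
behavior belongs to $\Lambda$ if and only if its projection lies on the cycle
(\ref{cycle}).

Fix a cell $s=(x,a,y,b)$. It restricts Alice to the strategies that answer $a$ to
$x$, and Bob to those that answer $b$ to $y$. On the projections, each restriction
either fixes one sign or imposes nothing. Fixing one sign selects four consecutive
points of the cycle. Fixing one sign for each user selects three consecutive points
or one point. In all cases, the projection of $\Lambda_s$ is a non-empty connected
part of the cycle.

Two members of $\Lambda_s$ with the same projection are joined within $\Lambda_s$ by
changing first Alice's strategy and then Bob's. A step between neighboring points of
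the projection of $\Lambda_s$ changes the signs of only one user. It can be made
within $\Lambda_s$ by changing the strategy of that user alone. Hence, $\Lambda_s$ is
connected.

In the setup of \cite{Acin07}, all marginals are unbiased and the CHSH correlators
are $(-1)^{xy}v/\sqrt2$. Alice's third output $a_2$ has correlation $v$ with Bob's
output for $y=0$, and zero correlation with his output for $y=1$. The CHSH facet has
sixteen vertices, namely the points of (\ref{cycle}) with either value of $a_2$. At
$v=1/\sqrt2$, the behavior is obtained by drawing a point of (\ref{cycle})
uniformly, and setting $a_2=b_0$ with probability $(1+v)/2$ and $a_2=-b_0$ otherwise.
This follows from (\ref{moments}). All sixteen weights are positive, so the behavior
lies in the relative interior of the facet. It depends continuously on $v$, and its
CHSH value is $2\sqrt2\,v$. The claim now follows from Theorem~\ref{thm:facet}.

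\end{appendices}

\end{document}
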